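\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{convention}[equation]{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\D}{\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\Htr}{H_{\mathrm{trig}}}
\newcommand{\Hth}{H_{\mathrm{th}}}
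\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\providecommand{\abs}[1]{\lvert #1\rvert}

\begin{document}

\title[Flow with surgery for mean convex domains]{Mean curvature flow with surgery for mean convex domains, with uniform estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth compact mean convex domain in $\R^N$, $N\geq 3$, can be evolved by a piecewise smooth mean curvature flow with surgery and with bounded curvature. The surgeries only remove thin parts of the domain. The ratio between the curvature that triggers a surgery and the curvature below which nothing is changed depends only on the dimension and the noncollapsing constant. Such a result was previously available for $2$-convex domains. We also prove a convexity estimate for these flows, and show that they converge to the level set flow at the optimal rate.
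\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
A compact mean convex domain that moves by mean curvature typically becomes singular before it has disappeared. There are two established ways to go on. The level set flow \cite{ES,CGG} passes through the singularities, whose structure is described by White's theory \cite{Wh1,Wh2,HK1}. A flow with surgery avoids them: when the curvature gets too large, the thin parts are cut away and the smooth flow is restarted.

For $2$-convex domains in $\R^N$, flows with surgery were constructed by Huisken--Sinestrari ($N\geq4$) \cite{HS}, Brendle--Huisken ($N=3$) \cite{BH}, and Haslhofer--Kleiner ($N\geq 3$) \cite{HK2}. The existence theorem \cite[Thm.~1.21]{HK2} is quantitative. The flow stays noncollapsed, its mean curvature never exceeds a threshold $\Htr$, and the part with curvature below a second threshold $\Hth$ is left alone. The required ratio $\Htr/\Hth$ depends only on three numbers that describe the initial domain.

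Without $2$-convexity the thin parts can look like $S^{N-1-j}\times\R^j$ with $j\geq 2$, and they can no longer be split off along isolated necks. Two recent advances address this situation. Sz\'ekelyhidi \cite{Sz} constructed, for any mean convex initial hypersurface, a flow that is adjusted by small isotopies at finitely many times and has only spherical and nondegenerate cylindrical singularities. By Sun--Wang--Xue \cite{SWX} these singularities act topologically as surgeries; see also \cite{DHS} for the finiteness of the number of singularities of generic flows. Bamler--Schulze--Wang \cite{BSW} showed that the arrival time function can be replaced near the singular set by a Morse function with the expected indices. The flows in \cite{Sz} are singular and have unbounded curvature, while the level sets in \cite{BSW} do not move by mean curvature near the singular set. Thus, neither construction gives a piecewise smooth flow with the estimates of \cite{HK2}.

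\subsection{Overview}
In this paper we construct such a flow for all mean convex domains in all dimensions. The main result is Theorem \ref{thm_existence}. It covers $k$-convex domains for every $2\leq k\leq N-1$, and its constants are scale invariant and uniform in the initial domain. Theorem \ref{thm_estimates} adds a convexity estimate and a sharp comparison with the level set flow.

For $k\geq3$ one has to expect that successive surgeries overlap, so that their errors could accumulate. We get around this by cutting, at every surgery time, down to a model that is fixed in advance. The model is a family of smooth domains $G_t$, built from the level set flow, that shrinks at least as fast as mean curvature flow (Theorem \ref{thm_barrier}). The flow with surgery is therefore trapped between $G_t$ and the level set flow. The key point is that this trap gets tight very quickly as one moves from the cutting scale $r$ to a larger scale $R$: its width, measured in time, is of order $r^2(r/R)^p$ for some $p>0$. This allows us to glue $G_t$ to the flow at a fixed multiple of the scale $r$. The gain comes from an explicit supersolution of the linearized equation, see Proposition \ref{prop_super}.

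\subsection{A smooth barrier}
Throughout, $N\geq 3$ and $2\leq k\leq N-1$ are fixed, and we do not indicate the dependence of constants on them. We write $\la_1\leq\ldots\leq\la_{N-1}$ for the principal curvatures. Following \cite{An,HK1}, a smooth domain $K$ with $H>0$ is called \emph{$\al$-Andrews} if at each $x\in\D K$ it has an interior and an exterior tangent ball of radius $\al/H(x)$.

\begin{definition}[Controlled initial condition, cf.~{\cite[Def.~1.15]{HK2}}]
Let $\al,\be,\gamma>0$. A smooth compact domain $K_0\subset\R^N$ is \emph{$(\al,\be,\gamma)$-controlled} if it is $\al$-Andrews and satisfies $\la_1+\ldots+\la_k\geq\be H$ and $H\leq\gamma$.
\end{definition}

For $k=N-1$ and $\be=1$ the second condition is empty. Hence every smooth compact domain with $H>0$ is controlled for suitable parameters. We denote the level set flow of $K_0$ by $\{L_t\}_{t\geq0}$.

\begin{theorem}[Smooth barrier]\label{thm_barrier}
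There is a constant $C=C(\al,\be)<\infty$ with the following property. If $K_0$ is $(\al,\be,\gamma)$-controlled and $0<r\leq (C\gamma)^{-1}$, then there is a decreasing family of smooth compact domains $\{G_t\}_{t\geq0}$ with $G_0=K_0$ such that:
\begin{enumerate}
\item $0<H\leq C/r$ on $\D G_t$. Apart from finitely many jumps, $G_t$ depends smoothly on $t$ and moves inwards with speed at least $H$.
\item $L_{t+Cr^2}\subseteq G_t\subseteq L_t$ for all $t\geq 0$.
\item For $t<t'$, the domain $G_t$ is diffeomorphic to $G_{t'}$ with finitely many handles of index at most $k-1$ attached.
\end{enumerate}
\end{theorem}

\subsection{Existence theory}
The following definition is modeled on \cite[Def.~1.17]{HK2}.

\begin{definition}[Flow with surgery]\label{def_flow}
Let $\mathbb H=(\Hth,\Htr)$. An \emph{$(\al,\be,\mathbb H)$-flow} consists of finitely many smooth mean curvature flows of compact domains in $\R^N$, defined on intervals $[t_{i-1},t_i]$ with $0=t_0<\ldots<t_m$. We write $K^-_{t_i}$ for the final domain of the $i$-th flow, $K^+_{t_i}$ for the initial domain of the next one, and set $K^+_{t_m}=\emptyset$ and $K_t=\emptyset$ for $t>t_m$. We require:
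\begin{enumerate}
\item All time slices are $\al$-Andrews and satisfy $\la_1+\ldots+\la_k\geq\be H$.
\item For $1\leq i\leq m$, the time $t_i$ is the first time at which the mean curvature of the $i$-th flow reaches $\Htr$, and $H\leq\frac12\Htr$ on $\D K^+_{t_i}$.
\item $K^+_{t_i}\subseteq K^-_{t_i}$. The closure of $K^-_{t_i}\setminus K^+_{t_i}$ contains no point of $\D K^-_{t_i}$ with $H\leq\Hth$, and it meets no closed ball of radius at least $\Hth^{-1}$ contained in $K^-_{t_i}$.
\item $K^-_{t_i}$ is diffeomorphic to $K^+_{t_i}$ with finitely many handles of index at most $k-1$ attached.
\end{enumerate}
\end{definition}

Our main result reads as follows.

\begin{theorem}[Existence of flow with surgery]\label{thm_existence}
For all $\al,\be>0$ there are constants $\al',\be'>0$ and $\Theta<\infty$, depending only on $\al$ and $\be$, with the following property. If
\[
\Htr\geq\Theta\max\{\Hth,\gamma\},
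\]
then every $(\al,\be,\gamma)$-controlled domain $K_0\subset\R^N$ is the initial condition of an $(\al',\be',\mathbb H)$-flow.
\end{theorem}

In particular, for mean convex domains the ratio $\Theta$ depends only on $N$ and the Andrews constant. The flows can be chosen to satisfy two further estimates.

\begin{theorem}[Convexity estimate and rate of convergence]\label{thm_estimates}
For every $\eps>0$ there is a constant $\Theta_\eps=\Theta_\eps(\al,\be)<\infty$ such that, if $\Htr\geq\Theta_\eps\max\{\Hth,\gamma\}$, then the flow $\{K_t\}$ in Theorem \ref{thm_existence} can be chosen so that:
\begin{enumerate}
\item $\la_1\geq-\eps H$ at all points with $H\geq\Theta_\eps\gamma$.
\item $L_{t+\Theta_\eps\Htr^{-2}}\subseteq K_t\subseteq L_t$ for all $t\geq0$.
\end{enumerate}
At surgery times this holds for both $K_t^-$ and $K_t^+$.
\end{theorem}

\begin{remark}
Convergence of $2$-convex flows with surgery to the level set flow is due to Head \cite{He} and Lauer \cite{La}. The order $\Htr^{-2}$ in (2) is optimal. Indeed, if $K_0$ is a ball, then Definition \ref{def_flow} forces $K^+_{t_1}=\emptyset$, and the level set flow survives for the additional time $\frac{N-1}{2}\Htr^{-2}$.
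\end{remark}

\begin{remark}
For $k=2$, the handles in Definition \ref{def_flow} correspond to cutting necks and discarding balls, but our flow is not the one constructed in \cite{HK2}. We do not glue in a standard cap, a surgery also moves the remaining part of the high curvature region slightly inwards, and $\al',\be'$ may be smaller than $\al,\be$. For general $k$, following the flow until it is empty recovers the handle decomposition of $k$-convex domains, which is known from \cite{Sha,Wu}; see also \cite{BSW}.
\end{remark}

\begin{remark}
Several ideas come from earlier work. Controlling a flow with surgery by barriers derived from the weak flow goes back to Lauer \cite{La} and was developed by Daniels-Holgate \cite{DH}. Mollifying the arrival time and bounding Morse indices through the concavity of its blowups is the method of \cite{BSW}. The transformation in Claim \ref{claim_transform} is a localized sup-convolution, cf.~\cite{LL}, and Lemma \ref{lem_morse} is quantitative transversality in the style of Yomdin \cite{Yo} and Donaldson \cite{Do}. Our contribution is to turn the smoothed arrival time into a barrier with a decaying, scale invariant error, and to use it to perform surgery on an actual mean curvature flow.
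\end{remark}

\noindent\emph{Organization of the paper.} Section \ref{sec_apriori} contains estimates for the arrival time and the supersolution. The barrier is constructed in Section \ref{sec_barrier}. In Section \ref{sec_existence} we define the surgery and prove Theorems \ref{thm_existence} and \ref{thm_estimates}. The transversality lemma is proved in Appendix \ref{app_morse}.

\section{A priori estimates for the arrival time}\label{sec_apriori}

By scaling we assume $\gamma=1$, and we may also assume $\al\leq1$. We write $D$ for Euclidean derivatives, $\nabla$ and $\Delta$ for intrinsic ones, $\nu$ for the outward unit normal, and $\D_t$ for the time derivative along normal trajectories. Hessians are measured in the operator norm. For a function $f$ we put $S_f=-D^2f$, and we denote the eigenvalues of a symmetric $N\times N$ matrix by $e_1\leq\ldots\leq e_N$. Parabolic balls are $P(x,t,\rho)=B(x,\rho)\times(t-\rho^2,t]$.

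\subsection{Known results}
We use the following facts. The numbering for \cite{HK1} is that of arXiv:1304.0926.

\begin{enumerate}[(F1)]
\item Smooth compact mean curvature flow preserves the $\al$-Andrews condition \cite{An} and the inequality $\la_1+\ldots+\la_k\geq\be H$, and $\la_1/H$ obeys the minimum principle \cite[App.~A]{HK1}. Since $\abs{A}^2\leq(N-1)\al^{-2}H^2$, an initial bound $H\leq H_0$ implies that the flow is smooth with $H<2H_0$ up to time $\al^2/(4NH_0^2)$.
\item The level set flow $\{L_t\}$ is an $\al$-Andrews flow in the sense of \cite{HK1}. In particular, it has the two tangent balls of radius $\al/H$ at all smooth points, and $\la_1+\ldots+\la_k\geq\be H$ there \cite[Thm.~1.5 and (1.17)]{HK1}.
\item If an $\al$-Andrews flow is defined in $P(x,t,\rho)$ and $x$ is a boundary point at time $t$ with $H(x,t)\leq\rho^{-1}$, then $\abs{\nabla^jA}(x,t)\leq C_j(\al)\rho^{-1-j}$ for all $j\geq0$ \cite[Thm.~1.8]{HK1}.
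\item A sequence of $\al$-Andrews flows in $P(0,0,\rho_i)$, with $\rho_i\to\infty$ and $H(0,0)=1$, subconverges smoothly on $\R^N\times(-\infty,0]$ to an $\al$-Andrews flow with convex time slices \cite[Thm.~1.12]{HK1}.
\item Suppose such a limit satisfies $\la_1+\ldots+\la_j\geq\be H$ everywhere, and $\la_1=\ldots=\la_{j-1}=0$ at $(0,0)$. Then at $(0,0)$ it agrees to all orders with a round shrinking cylinder $\R^{j-1}\times B^{N-j+1}$. This is \cite[Thm.~1.19]{HK1}, applied with arbitrarily small error.
\item On a convex ancient flow, $\D_tH+2\langle\nabla H,V\rangle+A(V,V)\geq0$ for all tangent vectors $V$. This is Hamilton's Harnack inequality \cite{Ha}; no curvature bound is needed by \cite[Cor.~3.4]{BLL}, see also \cite[Prop.~4.1]{Wa}.
\item We have $L_t=\{u\geq t\}$, where the \emph{arrival time} $u:K_0\to[0,\infty)$ vanishes exactly on $\D K_0$ \cite{ES}. It is twice differentiable with bounded second derivatives, it is smooth where $Du\neq0$, and its critical set has finite $(N-2)$-dimensional Hausdorff measure \cite{CM}.
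\end{enumerate}

We set $\ell=\abs{Du}$ on $K_0$, and $\ell=\infty$ outside $K_0$. At a point $x\in K_0$ with $\ell(x)>0$, the quantities $H$, $A$ and $\nu$ refer to the level set of $u$ through $x$. Thus $Du=-\nu/H$ and $\ell=1/H$. Differentiating this, with $\D_t=-H\D_\nu$, we get for tangent vectors $V$ that
\begin{equation}\label{eq_hessian}
S_u(V,V)=\frac{A(V,V)}{H},\qquad S_u(V,\nu)=-\frac{\nabla_VH}{H^2},\qquad S_u(\nu,\nu)=\frac{\D_tH}{H^3}.
\end{equation}
Likewise, every derivative of $u$ is a universal polynomial in $\nu$, $H^{-1}$ and the $\nabla^jA$. Therefore (F3) and scaling give
\begin{equation}\label{eq_derivs}
\abs{D^ju}\leq C_j(\al)\,\ell^{2-j}\qquad (j\geq1)\qquad\text{where } 0<\ell^2\leq u.
\end{equation}
From now on, $C_0=C_0(\al)\geq1$ denotes a bound for $\abs{D^2u}$ on this set. We also put $t_*=\al^2/(4N)$. By (F1), $\ell>\frac12$ on $\{u\leq t_*\}$.

\subsection{Concavity and a supersolution}
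Consider the operator
\[
\cM[f]=\tr\big(S_f|_{(Df)^\perp}\big),
\]
defined where $Df\neq0$. The boundary of $\{f\geq s\}$ has second fundamental form $S_f|_{(Df)^\perp}/\abs{Df}$ and mean curvature $\cM[f]/\abs{Df}$. As $s$ increases, it moves inwards with speed $1/\abs{Df}$. In particular $\cM[u]=1$. By \eqref{eq_hessian}, the linearization of $\cM$ at $u$ is
\begin{equation}\label{eq_lin}
\cL\psi=\D_t\psi-\Delta\psi-2\langle\nabla\log H,\nabla\psi\rangle=H^{-1}(\D_t-\Delta-\abs{A}^2)(H\psi).
\end{equation}
Write $[\psi]=\abs{D\psi}/\ell+\abs{D^2\psi}$. At points where $0<\ell^2\leq u$ and $[\psi]\leq\frac12$, Taylor's formula gives
\begin{equation}\label{eq_taylor}
\abs{\cL\psi}\leq C(\al)[\psi],\qquad \abs{\cM[u+\psi]-1-\cL\psi}\leq C(\al)[\psi]^2.
\end{equation}

\begin{proposition}[Concavity and supersolution]\label{prop_super}
There are $c_0>0$ and $p\in(0,1)$, depending only on $\al$ and $\be$, and for each $\eps>0$ there is $\La_0=\La_0(\al,\be,\eps)\geq2$, such that the following holds at all points with $0<\La_0^2\ell^2\leq u$.
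\begin{enumerate}
\item $e_1(S_u)\geq-\eps$ and $e_k(S_u)\geq2c_0$.
\item The function $b=(2H-\abs{A})^{1+p}/H$ satisfies
\[
\tfrac14\ell^{-p}\leq b\leq4\ell^{-p},\qquad \abs{D^jb}\leq C_j(\al)\ell^{-p-j},\qquad \cL b\geq\tfrac{p}{8N}\,\ell^{-2-p}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Consider any sequence of initial domains and points $x_i$ with $\ell(x_i)>0$ and $u(x_i)/\ell(x_i)^2\to\infty$. We move $(x_i,u(x_i))$ to the origin and rescale to make $H=1$ there. By (F2) and (F4), a subsequence converges smoothly to a convex ancient flow with $\la_1+\ldots+\la_k\geq\be H$. The matrices $S_u(x_i)$ converge to the matrix $S$ given by \eqref{eq_hessian} at the origin of the limit. Since
\[
S(V-\nu,V-\nu)=A(V,V)+2\nabla_VH+\D_tH\geq0
\]
for all tangent vectors $V$ by (F6), we have $S\geq0$.

Suppose that $\dim\ker S\geq k$. Then $A=S|_{\nu^\perp}$ has a kernel of dimension at least $k-1$. By (F5), $S$ is the matrix belonging to $\R^{k-1}\times B^{N-k+1}$. That matrix is a positive multiple of the projection to $\R^{N-k+1}$, so its kernel has dimension $k-1$, a contradiction. Hence $e_k(S)>0$. As the sequence was arbitrary, this proves (1).

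Convexity of the limits also gives $\abs{A}\leq\frac32H$ for $\La_0$ large. Hence $F=2H-\abs{A}$ lies between $H/2$ and $2H$, which gives the bounds for $b$. The bounds for $D^jb$ follow from \eqref{eq_derivs}, because $\ell^pb$ is a smooth function of $Du/\abs{Du}$ and $D^2u$ (note that $\ell\abs{A}\geq N^{-1/2}$).

The evolution equations for $H$ and $\abs{A}^2$ give
\[
(\D_t-\Delta)F=\abs{A}^2F+Q,\qquad Q=\frac{\abs{\nabla A}^2-\abs{\nabla\abs{A}}^2}{\abs{A}}\geq0.
\]
By \eqref{eq_lin} it follows that
\[
\frac{\cL b}{b}=p\abs{A}^2+(1+p)\frac QF-p(1+p)\frac{\abs{\nabla F}^2}{F^2}.
\]
Since $\abs{A}^2\geq H^2/N$, it suffices to show that the right hand side is at least $\frac p2\abs{A}^2$ for some $p$ and all large $\La_0$. If this fails, there is a sequence of points as above, and a sequence $p_i\to0$, with
\begin{equation}\label{eq_contr}
\tfrac12\abs{A}^2+\frac{1+p_i}{p_i}\,\frac QF<(1+p_i)\frac{\abs{\nabla F}^2}{F^2}\qquad\text{at }x_i.
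\end{equation}
After rescaling the right hand side is bounded, so $Q=0$ at the origin of the limit. By the equality case of the Cauchy--Schwarz inequality, $\nabla_jA=\xi_jA$ at this point for some vector $\xi$. If $\xi\neq0$, the Codazzi equations $\xi_jA_{lm}=\xi_lA_{jm}$ force $A$ to have rank one, and then (F5) with $j=N-1$ and $\be=1$ shows that $\nabla A=0$. So $\nabla A=0$ in any case. Hence the right hand side of \eqref{eq_contr} tends to zero after rescaling, whereas the left hand side is at least $\frac1{2N}$. This is a contradiction.
\end{proof}

\begin{convention}\label{conv}
We fix
\[
a=4N,\qquad 2c_1=\frac{c_0}{2N+ac_0},\qquad 0<\eps\leq\frac{\min\{c_1,1\}}{100N},
\]
and the corresponding $\La_0$. Unless stated otherwise, $c>0$ and $C,C_j<\infty$ denote constants that depend only on $\al,\be,\eps$ (and $j$), and may change from line to line. The scale $r$ will always be smaller than such a constant. The constants $C_0,c_0,c_1,p$ keep their meaning, and do not depend on $\eps$.
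\end{convention}

On the interior of $K_0$ define $\kappa=\La_0^2\ell^2/u$, and put
\[
\Om=\{\kappa<1\},\qquad \ell_0=\frac{\sqrt{t_*}}{2\La_0}.
\]
Since $\ell>\frac12$ on $\{u\leq t_*\}$, we have $\Om\subseteq\{u>t_*\}$ and $\{\ell\leq\ell_0\}\subseteq\{\kappa\leq\frac14\}$. By (F7) and \eqref{eq_derivs}, $Du$ is locally $C_0$-Lipschitz in $\Om$. Consequently,
\begin{equation}\label{eq_lip}
\min\{\ell,\ell_0\}\text{ is $C_0$-Lipschitz on }\R^N.
\end{equation}
Integrating the bounds for $D^2u$ and $Du$ along segments, we also see that if $\kappa(x)\leq\frac12$ and $\ell(x)>0$, then
\begin{equation}\label{eq_ball}
B\big(x,\tfrac{\ell(x)}{20C_0}\big)\subseteq\Om,\qquad\text{and } \abs{\ell-\ell(x)}\leq\tfrac1{20}\ell(x)\text{ on this ball.}
\end{equation}
Finally, by Proposition \ref{prop_super}, almost everywhere in $\Om$ the matrix $S_u$ lies in the set
\begin{equation}\label{eq_convexset}
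\{e_1\geq-\eps,\quad e_1+\ldots+e_k\geq c_0,\quad e_N\leq C_0\}.
\end{equation}
This set is convex, since $e_1+\ldots+e_j$ is a concave function of the matrix.

\subsection{Level sets of almost concave functions}
For $n\geq 1$ let $\cS_n$ be the set of symmetric matrices with
\[
e_1\geq-n\eps,\qquad e_k\geq2c_1-n\eps,\qquad e_N\leq C_0+n\eps.
\]
Adding a symmetric matrix of norm at most $\eps$ maps $\cS_n$ into $\cS_{n+1}$. Matrices in $\cS_7$ have norm at most $2C_0$ and satisfy $e_1+\ldots+e_k\geq c_1$. The constants in Theorem \ref{thm_existence} will be
\[
\al'=\min\Big\{\al,\frac{c_1}{4C_0}\Big\},\qquad \be'=\min\Big\{\be,\frac{c_1}{2NC_0}\Big\}.
\]

\begin{lemma}\label{lem_level}
Let $f$ be smooth on an open set $U$, with $S_f\in\cS_7$. Let $K$ be a domain with $K\cap U=\{f\geq s\}$, and let $x\in\D K\cap U$ be a point with $q=\abs{Df(x)}>0$. Then at $x$ we have
\[
\frac{c_1}{q}\leq H\leq\frac{2NC_0}{q},\qquad \la_1+\ldots+\la_k\geq\be'H,\qquad \la_1\geq-\frac{7\eps}{c_1}H.
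\]
If $B(x,q/C_0)\subseteq U$, then $K$ satisfies the $\al'$-Andrews condition at $x$.
\end{lemma}

\begin{proof}
The numbers $q\la_i$ are the eigenvalues of the restriction of $S_f$ to a hyperplane, so $e_i\leq q\la_i\leq 2C_0$. This gives $q\la_1\geq-7\eps$ and $qH\geq q(\la_1+\ldots+\la_k)\geq c_1$, and the inequalities follow.

The two tangent balls at $x$ of radius $\rho=q/(4C_0)\geq\al'/H$ lie in $U$. If $x+z$ is in the inner one, then $f(x+z)-s\geq\frac{q}{2\rho}\abs{z}^2-C_0\abs{z}^2=C_0\abs{z}^2$. In the same way, $f(x+z)-s\leq-C_0\abs{z}^2$ on the outer one.
\end{proof}

\section{Construction of the barrier}\label{sec_barrier}

\subsection{A smooth subsolution}
We first replace $u$ by a smooth function whose level sets move at least as fast as mean curvature flow, up to an error that is integrable in time.

\begin{proposition}[Smooth subsolution]\label{prop_sub}
There is $\La_1=\La_1(\al,\be,\eps)$ such that for all sufficiently small $r>0$, and with $\si=\La_1r$, there is a smooth function $w$ on $K_0$, positive in the interior, with the following properties.
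\begin{enumerate}
\item $\abs{w-u}\leq Cr^2$, and $w=u$ outside $\{\kappa\leq\frac12\}$.
\item On $\{\ell\leq3\si\}$ we have $\abs{Dw}\leq4\si$. On $K_0\cap\{\ell\geq3\si\}$ we have
\[
0\leq u-w\leq Cr^2(r/\ell)^p,\qquad \tfrac12\ell\leq\abs{Dw}\leq2\ell,
\]
and on $\Om\cap\{\ell\geq3\si\}$ also $\abs{D^jw}\leq C_j\ell^{2-j}$ for $j\geq1$.
\item $S_w\in\cS_4$ on $\Om$.
\item $\cM[w]\leq1+\mu(w)$ where $Dw\neq0$, with $\mu(s)=Cr^{2+p}(1+s)^{-1-p/2}$.
\item The \emph{core} $\{\abs{Dw}\leq r\}$ is contained in $\{\ell<3\si\}$. On the core, $S_w\leq\frac1{4N}$ and $\abs{D^3w}\leq C/r$.
\end{enumerate}
\end{proposition}

\noindent\emph{Outline of the proof.} Mollifying $u$ at scale $r$ changes $\cM$ by a definite amount, possibly in the wrong direction. We repair this by a sup-convolution, which never increases $\cM$ and makes it small in the core. The sup-convolution has to be switched off at the larger scale $\si$, and this causes an error of size $r/\si$. To absorb that error, we first subtract from $u$ a truncated multiple of the supersolution $b$.

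\begin{proof}
Until $\La_1$ is chosen, all constants are independent of $\La_1$. We take $r$ so small that $4\si\leq\ell_0$.

Fix a smooth, concave, nondecreasing function $\theta:\R\to\R$ that equals the identity on $(-\infty,8]$ and is constant on $[16,\infty)$. Since $\theta'$ is nonnegative and has bounded second derivative, we have $(\theta'')^2\leq C\theta'$. Fix also a cutoff function $\zeta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,\frac14]$ and $\zeta=0$ on $[\frac12,\infty)$. Define
\[
\varphi=\si^2\zeta(\kappa)\,\theta(\si^pb).
\]
With $c_2=64^{-1/p}$, this function is constant on $\{0<\ell\leq c_2\si\}$. We extend it by this constant to $\{\ell=0\}$ and by zero outside $\Om$. Then $\varphi$ is smooth. On $\Om\cap\{\ell>0\}$ we have $\abs{D^j\kappa}\leq C_j\ell^{-j}$ by \eqref{eq_derivs}, and hence
\begin{equation}\label{eq_phi}
\varphi\geq0,\qquad \abs{D^j\varphi}\leq C_j\si^2(\si/\ell)^p\ell^{-j}\quad(j\geq0).
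\end{equation}
Since $\varphi$ is constant where $\ell\leq c_2\si$, it follows that $\varphi\leq C\si^2$ and $[\varphi]\leq C$.

\begin{claim}\label{claim_gain}
There is $\de=\de(\al,\be,\eps)>0$ such that $\de[\varphi]\leq\eps$ and, at points with $\ell>0$,
\begin{align}
\cM[u-\de\varphi]&\leq1-\tfrac{\de p}{16N}\,\theta'(\si^pb)\,(\si/\ell)^{2+p}&&\text{if }\kappa\leq\tfrac14,\label{eq_gain}\\
\cM[u-\de\varphi]&\leq1+C\si^{2+p}(1+u)^{-1-p/2}&&\text{in general}.\label{eq_loss}
\end{align}
\end{claim}

\begin{proof}
Where $\kappa\leq\frac14$, the concavity of $\theta$, \eqref{eq_lin} and Proposition \ref{prop_super} give
\[
\cL\varphi\geq\si^{2+p}\theta'\,\cL b\geq\tfrac p{8N}\,\theta'\,(\si/\ell)^{2+p}.
\]
Here $\theta'$ and $\theta''$ are evaluated at $\si^pb$, and they vanish unless $\ell\geq c_2\si$. Therefore
\[
[\varphi]^2\leq C(\theta'+\abs{\theta''})^2(\si/\ell)^{4+2p}\leq C\theta'\,(\si/\ell)^{2+p}.
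\]
By \eqref{eq_taylor} this proves \eqref{eq_gain} for small $\de$. Where $\frac14\leq\kappa\leq\frac12$ we have $u\geq t_*$ and thus $\ell^2\geq c(1+u)$, so \eqref{eq_loss} follows from \eqref{eq_taylor} and \eqref{eq_phi}. At all other points $\varphi$ vanishes identically nearby.
\end{proof}

Next we smooth. Assume $\La_1\geq2/c_2$, so that $\varphi$ is constant on $\{\ell\leq2r\}$. Let $\tilde u$ be the convolution of $u$ with a standard mollifier of radius $\vartheta r$. Let $\chi$ be a cutoff function of $\ell/r$ that equals $1$ on $\{\ell\leq r/8\}$ and $0$ on $\{\ell\geq r/4\}$, and put
\[
v=u-\de\varphi+\chi\,(\tilde u-u).
\]
This function is smooth. On $\{\ell\leq r/8\}$ the matrix $S_v=S_{\tilde u}$ is an average of values of $S_u$, so it lies in the convex set \eqref{eq_convexset}. There we also have $\abs{D^3v}\leq C/(\vartheta r)$ and $\abs{Dv-Du}\leq C_0\vartheta r$. On $\{r/8\leq\ell\leq r/4\}$, \eqref{eq_derivs} and \eqref{eq_lip} give $\abs{D^j(\tilde u-u)}\leq C\vartheta r^{2-j}$ for $j\leq3$, provided $\vartheta$ is small. We can thus fix $\vartheta=\vartheta(\al,\be,\eps)$ such that $S_v$ is within $\eps$ of the set \eqref{eq_convexset} throughout $\Om$. In particular,
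\begin{equation}\label{eq_Sv}
e_1(S_v)\geq-2\eps,\qquad e_k(S_v)\geq\frac{c_0}{2N},\qquad e_N(S_v)\leq C_0+\eps\qquad\text{on }\Om.
\end{equation}
We can also arrange that $\abs{Dv}\leq r/2$ on $\{\ell\leq r/4\}$. On $\{\ell\geq r/4\}$ we have $v=u-\de\varphi$ and $0.9\ell\leq\abs{Dv}\leq1.1\ell$. On $\{\ell\leq2r\}$ we have $\abs{D^3v}\leq C/r$.

Finally, choose a smooth function $h(q)=\hat h(\abs{q})$ on $\R^N$ such that $\hat h=0$ on $[2\si,\infty)$, $0\leq\hat h'\leq2ar$ everywhere, and
\[
\hat h'(s)=as\ \text{ on }[0,r],\qquad 0\leq\hat h''\leq a\ \text{ on }[0,\si],\qquad \abs{\hat h''}\leq\frac{4ar}{\si}\ \text{ on }[\si,2\si].
\]
The matrix $M=(D^2h)(Dv)$ equals $a$ times the identity where $\abs{Dv}\leq r$. It satisfies $0\leq M\leq a$ where $\abs{Dv}\leq\si$, and $\abs{M}\leq4a/\La_1$ where $\abs{Dv}\geq\si$.

\begin{claim}\label{claim_transform}
If $\La_1$ is large, then $X(y)=y-(Dh)(Dv(y))$ is a diffeomorphism of $K_0$. The function $w$ defined by
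\[
w(X(y))=v(y)+h(q)-\langle q,Dh(q)\rangle,\qquad q=Dv(y),
\]
satisfies
\begin{equation}\label{eq_transform}
Dw\circ X=Dv,\qquad S_w\circ X=S_v(1+MS_v)^{-1}.
\end{equation}
Where $\abs{Dv}\leq\si$, we have
\begin{equation}\label{eq_order}
S_v(1+aS_v)^{-1}\leq S_w\circ X\leq S_v.
\end{equation}
\end{claim}

\begin{proof}
The map $X$ is the identity outside the set $\{\abs{Dv}<2\si\}$, whose closure is a compact subset of $\{\ell<3\si\}\subset\Om$. We extend it by the identity to $\R^N$. Its derivative is $DX=1+MS_v$. If $0\leq M\leq a$, this matrix has the same eigenvalues as $1+M^{1/2}S_vM^{1/2}\geq1-2a\eps\geq\frac12$. If $\abs{M}\leq4a/\La_1$, it is invertible for $\La_1$ large. So $X$ is a proper local diffeomorphism of $\R^N$, and hence a diffeomorphism.

The differential of the formula for $w\circ X$ is $\langle q,dy-M\,dq\rangle=\langle q,dX\rangle$. This gives the first identity in \eqref{eq_transform}, and differentiating it gives the second one.

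For fixed $S=S_v(y)$ and symmetric $M$ with $0\leq M\leq a$, the matrix $\Sigma(M)=S(1+MS)^{-1}=(1+SM)^{-1}S$ is symmetric. Its derivative in a direction $M'\geq0$ is $-\Sigma M'\Sigma\leq0$. Hence $\Sigma(a)\leq\Sigma(M)\leq\Sigma(0)$, which is \eqref{eq_order}.
\end{proof}

We now verify (3) and (4) at a point $X(y)$, according to the size of $q=Dv(y)$. By \eqref{eq_transform}, $\cM[w](X(y))$ and $\cM[v](y)$ are traces over the same hyperplane $q^\perp$.

If $\abs{q}\leq\si$, then $S_w\in\cS_4$ by \eqref{eq_Sv}, \eqref{eq_order} and the choice of $c_1$. If $\abs{q}\leq r$, then moreover $S_w=S_v(1+aS_v)^{-1}\leq1/a$, and so $\cM[w]\leq\frac14$ when $q\neq0$. If $r\leq\abs{q}\leq\si$, then $v=u-\de\varphi$ near $y$, and $\cM[w]\leq\cM[v]\leq1$ by \eqref{eq_order} and \eqref{eq_gain}.

If $\si\leq\abs{q}\leq2\si$, then $\si/2\leq\ell(y)\leq3\si$. Hence $\si^pb\leq8$, and \eqref{eq_gain} gives $\cM[v]\leq1-\de p/(432N)$. On the other hand, $\abs{S_w(X(y))-S_v(y)}\leq C/\La_1$. We fix $\La_1$ so large that $S_w\in\cS_4$ and $\cM[w]\leq1$ at these points as well.

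If $\abs{q}\geq2\si$, then $X(y)=y$, and $w=u-\de\varphi$ to second order at $y$. Here (3) and (4) follow from \eqref{eq_Sv} and \eqref{eq_loss}.

From now on the constants may depend on $\La_1$. We have $\abs{X-\id}\leq2ar$ and $\abs{w\circ X-v}\leq Cr^2$, and $\abs{Dv}\leq Cr$ near the points moved by $X$. This proves (1). Since $u>t_*$ on $\Om$, it also shows that $w$ is positive in the interior. The map $X$ preserves $\{\ell\leq3\si\}$, and $w=u-\de\varphi$ on $\{\ell\geq3\si\}$, so (2) follows from \eqref{eq_transform}, \eqref{eq_derivs} and \eqref{eq_phi}. The core is the image under $X$ of $\{\abs{Dv}\leq r\}\subseteq\{\ell\leq2r\}$. On the latter set $\abs{D^3v}\leq C/r$, and on the former $M=a$ and $\abs{(DX)^{-1}}\leq2$. Differentiating \eqref{eq_transform} then completes the proof of (5).
\end{proof}

\subsection{Jumping over the critical points}
The level sets of $w$ may still be singular. We first make the critical points uniformly nondegenerate, and then let the level sets jump across them.

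Let $Z=\{\abs{Dw}\leq r/2\}$ and $r_1=r/(40C_0)$. Since $\abs{D^2w}\leq2C_0$ on the core, the $4r_1$-neighborhood of $Z$ lies in the core. We apply Lemma \ref{lem_morse} to $y\mapsto r_1^{-2}w(r_1y)$. This gives a constant $\eta=\eta(\al,\be,\eps)\in(0,1)$ and a function $w_1$, equal to $w$ outside a compact subset of the interior of the core, such that $\abs{D^j(w_1-w)}\leq\eps r_1^{2-j}$ for $j\leq3$, and such that the following holds. If $\abs{Dw_1(x)}<\eta r_1$, then $x\in Z$ and all eigenvalues of $D^2w_1(x)$ have modulus at least $\eta$.

Choose $r_2=cr\leq r_1$ so small that $\abs{D^2w_1-D^2w_1(x)}\leq\eta/2$ on $B(x,2r_2)$ for all $x\in Z$. If $\abs{Dw_1(x)}<\eta r_1$, then the map $Dw_1$ stretches distances in $B(x,2r_2)$ by a factor at least $\eta/2$, and the image of $B(x,r_2/2)$ contains $B(Dw_1(x),\eta r_2/4)$. It follows that $w_1$ has finitely many critical points $z$, that the balls $B(z,r_2)$ are disjoint and lie in the core, and that
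\begin{equation}\label{eq_gradw1}
\begin{aligned}
\abs{Dw_1(x)}&\geq\tfrac\eta2\abs{x-z}&&\text{for }x\in B(z,r_2),\\
\abs{Dw_1(x)}&\geq\tfrac\eta4r_2&&\text{for }x\notin\textstyle\bigcup_zB(z,r_2/2).
\end{aligned}
\end{equation}

Let $\psi_z$ be a bump function supported in $B(z,r_2)$, with $0\leq\psi_z\leq\tau$, and with $\psi_z=\tau$ on $B(z,r_2/2)$. We choose the height $\tau=cr^2$ so small that $\abs{D\psi_z}\leq\eta r_2/8$ and $\abs{D^2\psi_z}\leq\eps$. Consider any function
\begin{equation}\label{eq_family}
f=w_1+\sum_zm_z\psi_z,\qquad m_z\in[0,1].
\end{equation}
It equals $w$ outside the core, it has the same critical points as $w_1$, and $S_f\in\cS_6$ on $\Om$. On the core $S_f\leq\frac1{4N}+2\eps\leq\frac1N$, and hence $\cM[f]\leq1$. Therefore
\begin{equation}\label{eq_fsub}
\cM[f]\leq1+\mu(f)\qquad\text{wherever }Df\neq0.
\end{equation}

For $s\geq0$, let $w^s$ be the function \eqref{eq_family} with $m_z=1$ if $s<s_z:=w_1(z)+\tau/2$, and with $m_z=0$ otherwise. Thus $w^s$ is nonincreasing and piecewise constant in $s$, and $\abs{w^s(z)-s}\geq\tau/2$ at every critical point $z$. If $w^s(x)=s$ and $x\in B(z,r_2/2)$, then $\tau/2\leq C_0\abs{x-z}^2$. Together with \eqref{eq_gradw1}, this gives a constant $\eta_1=\eta_1(\al,\be,\eps)>0$ with
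\begin{equation}\label{eq_transverse}
\abs{Dw^s}\geq\eta_1r\qquad\text{on }\{w^s=s\},\quad\text{for all }s\geq0.
\end{equation}

Let $T$ be the solution of $T'=1+\mu(T)$ with $T(0)=0$. Then
\begin{equation}\label{eq_T}
0\leq T(t)-t\leq\int_0^\infty\mu(s)\,ds\leq Cr^{2+p}.
\end{equation}
We define the barrier by
\begin{equation}\label{eq_G}
G_t=\{x\in K_0: w^{s}(x)\geq s\},\qquad s=T(t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_barrier}]
By \eqref{eq_transverse}, the sets $G_t$ are smooth compact domains (eventually empty), with $G_0=K_0$. The family is decreasing and right-continuous, and it is smooth except at the finitely many times when $T(t)=s_z$ for some $z$. The inward speed is $T'/\abs{Dw^s}$, which is at least $H=\cM[w^s]/\abs{Dw^s}$ by \eqref{eq_fsub}. In $\Om$ we have $0<H\leq C/r$ by Lemma \ref{lem_level}, and outside $\Om$ we have $H=1/\ell\leq1/\ell_0$. This proves (1).

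By (1) and the maximum principle, a smooth compact flow of hypersurfaces that is disjoint from $G_t$ at one time remains so. Since the level set flow is the largest family with this property, $G_t\subseteq L_t$. The other inclusion in (2) follows from $w^s\geq u-Cr^2$ and \eqref{eq_T}.

Between the jumps, $G_t$ changes by an isotopy. At a jump we lower the relevant coefficients $m_z$ from $1$ to $0$, one at a time. So we have to compare $\{f+\psi_z\geq s\}$ with $\{f\geq s\}$, where $s=s_z$, the function $f$ is of the form \eqref{eq_family} with $m_z=0$, and $\abs{f-s}\geq\tau/2$ at all critical points. For small $\tau'>0$ consider the function $(s-f)/(\psi_z+\tau')$. Its sublevel set at level $0$ is $\{f\geq s\}$. Its sublevel set at level $1$ is $\{f+\psi_z\geq s-\tau'\}$, which is diffeomorphic to $\{f+\psi_z\geq s\}$. A critical point with value $m\in[0,1]$ is a critical point of $f+m\psi_z$, hence of $w_1$, and for $\tau'<\tau/2$ the only one is $z$. The Hessian there is $S_{w_1}(z)/(\tau+\tau')$. It is nondegenerate and has at most $k-1$ negative eigenvalues, because $e_k>0$. Now (3) follows from Morse theory.
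\end{proof}

We also note the comparison principle for the barrier. If $\{K_t\}_{t\in[t',t'']}$ is a smooth compact mean curvature flow, then
\begin{equation}\label{eq_comparison}
G_{t'}\subseteq K_{t'}\quad\Longrightarrow\quad G_t\subseteq K_t\ \text{ for all }t\in[t',t''].
\end{equation}
Indeed, for $\tau'>0$ the domain $G_{t'+\tau'}$ lies in the interior of $K_{t'}$. So $G_{t+\tau'}\subseteq K_t$ by the maximum principle, and we can let $\tau'\to0$.

\section{Existence of mean curvature flow with surgery}\label{sec_existence}

Given a large trigger curvature $\Htr$, we define $r$ and $\varrho$ by
\begin{equation}\label{eq_trig}
\Htr=\frac{8NC_0}{\eta_1r},\qquad \varrho=\frac{\al'}{10\Htr},
\end{equation}
and let $G_t$ be the barrier \eqref{eq_G} at scale $r$. The three lengths $r$, $\varrho$ and $\Htr^{-1}$ are comparable in the sense of Convention \ref{conv}.

By (F3), there are constants $\Gamma_j=\Gamma_j(\al')$ with the following property. If a smooth $\al'$-Andrews flow with $H\leq\Htr$ is defined in $P(x,t,\al'N^{-1/2}\Htr^{-1})$, and $x$ is a boundary point at time $t$, then at $(x,t)$ we have
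\begin{equation}\label{eq_tame}
\abs{\nabla^jA}\leq\Gamma_j\Htr^{1+j}\qquad(j\geq0).
\end{equation}
We call a smooth compact domain $K$ \emph{tame on a set $V$} if it is $\al'$-Andrews, satisfies $H\leq\Htr$ everywhere, and satisfies \eqref{eq_tame} on $\D K\cap V$.

\subsection{Closeness to the barrier}
In this subsection $t\geq t_*$, and $R$ is any scale with $\La r\leq R\leq\ell_0$, where $\La=\La(\al,\be,\eps)$ is sufficiently large. The constants do not depend on $R$ or $t$.

\begin{lemma}[The barrier at large scales]\label{lem_outer}
\mbox{}
\begin{enumerate}
\item At each $y\in\D G_t$ with $\ell(y)\geq R/4$, the domain $G_t$ has interior and exterior tangent balls of radius $cR$, and $\abs{\nabla^jA}\leq C_jR^{-1-j}$.
\item Each $y\in L_t$ with $\ell(y)\geq R/4$ satisfies $\dist(y,G_t)\leq d_R$, where
\[
d_R=Cr\,(r/R)^{1+p}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=T(t)$ and $B=B(y,R/(400C_0))$. By \eqref{eq_lip} we have $\ell\geq R/5\geq3\si$ on $B$, and so $w^s=w$ on $B\cap K_0$.

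(1) If $B$ is disjoint from $\{\kappa\leq\frac12\}$, then $G_t\cap B=L_s\cap B$. Since $H(y)\leq4/R$ and $s\geq t_*\geq R^2$, the assertion follows from (F2) and (F3). Otherwise $B$ contains a point $x$ with $\kappa(x)\leq\frac12$. By \eqref{eq_ball}, $B$ is then contained in $\Om$, and $\ell$ is comparable to $\ell(x)\geq R/5$ on $B$. So on $B$ we have $\abs{Dw}\geq\frac12\ell$ and $\abs{D^jw}\leq C_j\ell^{2-j}$. This gives the curvature bounds, and Taylor's formula gives the tangent balls as in Lemma \ref{lem_level}.

(2) By Proposition \ref{prop_sub}, \eqref{eq_T} and $R\leq1$,
\[
s-w(y)\leq(s-t)+(u-w)(y)\leq Cr^2(r/R)^p.
\]
If $y\notin G_t$, we follow the gradient line of $w$ that starts at $y$, with unit speed. It stays in the interior of $K_0$, and $\abs{Dw}\geq R/10$ as long as it is in $B$. For $\La$ large it therefore reaches $\{w=s\}$ inside $B$, after length at most $Cr^2(r/R)^p/R$.
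\end{proof}

The next proposition upgrades the trapping to closeness in $C^2$ at scale $R$, although the domain $K$ is only known to be regular at the much smaller scale $r$. This is the place where we need $p>0$. Signed distance functions are taken to be positive inside.

\begin{proposition}[Closeness]\label{prop_close}
Let $K$ be tame on $\{\ell\geq R/2\}$, with $G_t\subseteq K\subseteq L_t$. Let $d$ and $d_G$ be the signed distance functions of $K$ and $G_t$. Then on the open set
\[
O=\{\ell>\tfrac9{10}R\}\cap\{\abs{d_G}<\varrho\}
\]
the functions $d_G$ and $g=d-d_G$ are smooth, with $\abs{D^jd_G}\leq C_jR^{1-j}$ for $j\geq1$, and
\begin{equation}\label{eq_g}
0\leq g\leq d_R,\qquad \abs{D^jg}\leq Cr^{1-j}(r/R)^{1+p/2}\quad(j=0,1,2).
\end{equation}
If $x\in\D K$ and $\ell(x)\geq R$, then the nearest point $y\in\D G_t$ satisfies $\abs{x-y}\leq d_R$, and
\begin{equation}\label{eq_curvclose}
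\abs{D^2d(x)-D^2d_G(y)}\leq C(r/R)^{p/2}R^{-1}.
\end{equation}
In particular, $H(x)\leq C/R$.
\end{proposition}

\begin{proof}
Let $x\in O$. For $\La$ large we have $d_R\leq\varrho/10$, and by \eqref{eq_lip} also $\ell\geq R/2$ on $B(x,20\varrho)$. Let $x'\in B(x,\varrho)$, and let $y'$ be a nearest point on $\D G_t$, so that $\abs{x'-y'}<2\varrho$. By Lemma \ref{lem_outer}(1), $d_G$ is smooth near $x'$, with the stated bounds.

Let $B(z,4\varrho)$ be the exterior tangent ball of $G_t$ at $y'$. It is contained in $B(x,20\varrho)$. By Lemma \ref{lem_outer}(2), the smaller ball $B(z,4\varrho-d_R)$ is disjoint from $L_t$, and hence from $K$. Since signed distance functions are monotone under inclusion,
\[
d_G(x')\leq d(x')\leq\abs{x'-z}-(4\varrho-d_R)=d_G(x')+d_R.
\]
In particular $\abs{d}<3\varrho$ on $B(x,\varrho)$. As $K$ has tangent balls of radius $10\varrho$ on both sides and satisfies \eqref{eq_tame} on $B(x,4\varrho)$, the function $d$ is smooth on $B(x,\varrho)$ with $\abs{D^md}\leq C_mr^{1-m}$ for all $m\geq1$. So on this ball $\abs{g}\leq d_R$ and $\abs{D^mg}\leq C_mr^{1-m}$. The standard interpolation inequality on $B(x,\varrho)$ gives
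\[
\abs{D^jg}\leq C_m\,r^{1-j}\,(d_R/r)^{1-j/m}\qquad(0\leq j\leq2<m).
\]
Choosing $m$ with $(1+p)(1-2/m)\geq1+p/2$, we obtain \eqref{eq_g}.

A point $x\in\D K$ with $\ell(x)\geq R$ lies in $L_t$ but not in the interior of $G_t$. Hence $\abs{d_G(x)}\leq d_R$ and $x\in O$. The left hand side of \eqref{eq_curvclose} is at most $\abs{D^2g(x)}+Cd_RR^{-2}$, which proves the inequality. Finally, $H(x)=-\tr D^2d(x)$.
\end{proof}

\subsection{The surgery}
We now let $R=\La_2r$, where $\La_2=\La_2(\al,\be,\eps)$ is large, and put
\[
\rho=20NR,\qquad R_1=2R+3C_0\rho.
\]
We take $r$ so small that $12R_1\leq\ell_0$. The constants $C$ below do not depend on $\La_2$.

\begin{proposition}[Surgery]\label{prop_surgery}
Let $t\geq t_*$. Let $K^-$ be tame on $\R^N$, with $\la_1+\ldots+\la_k\geq\be'H$ and $G_t\subseteq K^-\subseteq L_t$. Then there is a smooth compact domain $K^+$, possibly empty, such that:
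\begin{enumerate}
\item $G_t\subseteq K^+\subseteq K^-$, the domains $K^+$ and $K^-$ agree on $\{\ell\geq2R\}$, and $K^+$ is diffeomorphic to $G_t$.
\item The closure of $K^-\setminus K^+$ meets no closed ball of radius at least $\rho$ contained in $K^-$.
\item $K^+$ is $\al'$-Andrews, with $\la_1+\ldots+\la_k\geq\be'H$ and $H\leq\frac12\Htr$.
\item $\la_1\geq-\frac{7\eps}{c_1}H$ on $\D K^+\cap\{\ell<R_1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop_close} to $K=K^-$. Let $\chi$ be a cutoff function of $\ell/R$ that equals $0$ on $\{\ell\leq R\}$ and $1$ on $\{\ell\geq2R\}$. By \eqref{eq_derivs}, $\abs{D^j\chi}\leq C_jR^{-j}$. Let $\xi:\R\to[0,1]$ be a cutoff function with compact support in $(-1,1)$ that equals $1$ on $[-\frac12,\frac12]$. Define
\[
\psi=\chi\,\xi(d_G/\varrho)\,g,\qquad \Psi=\id+\psi\,Dd_G.
\]
The function $\psi$ has compact support in $O$, and we extend $\Psi$ by the identity. (If $G_t=\emptyset$, then $O=\emptyset$ and $\Psi=\id$.) By Proposition \ref{prop_close},
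\begin{equation}\label{eq_Psi}
\abs{\Psi-\id}\leq d_R,\qquad \abs{D\Psi-1}\leq C\La_2^{-1},\qquad \abs{D^2\Psi}\leq C\La_2^{-p/2}R^{-1}.
\end{equation}
For $\La_2$ large, $\Psi$ is thus a diffeomorphism of $\R^N$. It moves points along the normal lines of $\D G_t$, so $d_G\circ\Psi=d_G+\psi$. We set
\[
K^+=\Psi^{-1}(G_t)=\{d_G+\psi\geq0\}.
\]

Since $0\leq\psi\leq g$ on $O$, we have $G_t\subseteq K^+\subseteq K^-$. If $x\in K^-\setminus G_t$ and $\ell(x)\geq2R$, then $\abs{d_G(x)}\leq d_R\leq\varrho/2$ by Lemma \ref{lem_outer}(2). Hence $(d_G+\psi)(x)=d(x)\geq0$, that is, $x\in K^+$. This proves (1).

By (1) and Theorem \ref{thm_barrier}(2), the closure of $K^-\setminus K^+$ is contained in
\[
E=\{\ell\leq2R\}\cap\{u\leq t+Cr^2\}.
\]
To prove (2), it suffices to show that no closed ball $\bar B(z,\rho)\subseteq L_t$ contains a point $x\in E$, because a larger ball is a union of balls of radius $\rho$. Suppose otherwise. Comparison with a shrinking ball gives $u(z)\geq t+\frac{\rho^2}{2(N-1)}$. On the other hand, $\bar B(z,\rho)\subset\Om$ by \eqref{eq_lip}, and $D^2u\leq\eps$ almost everywhere in $\Om$. So for $\La_2$ large,
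\[
u(z)\leq u(x)+2R\rho+\tfrac\eps2\rho^2\leq t+Cr^2+\Big(\frac1{10N}+\frac\eps2\Big)\rho^2\leq t+\frac{\rho^2}{4N}.
\]
This is a contradiction, and (2) follows.

To prove (3) and (4), let $x\in\D K^+$.

\noindent\emph{Case 1: $\ell(x)\geq R_1$.} Near $x$ the domains $K^+$ and $K^-$ agree. So $\la_1+\ldots+\la_k\geq\be'H$ at $x$, and by Proposition \ref{prop_close} we have $H(x)\leq C/R\leq\frac12\Htr$ for $\La_2$ large. The exterior ball of radius $\al'/H(x)$ for $K^-$ is also an exterior ball for $K^+$. The interior ball is contained in $K^+$ by (2) if its radius is at least $\rho$. If its radius is less than $\rho$, then by \eqref{eq_lip} it lies in $\{\ell>2R\}$, where the two domains agree.

\noindent\emph{Case 2: $\ell(x)<R_1$.} Let $s=T(t)$ and $U=\{\ell<10R_1\}$. Then $\Psi(U)\subseteq\{\ell<11R_1\}\subset\Om$, and $K^+\cap U=\{f\geq s\}$, where $f=w^s\circ\Psi$. We have
\[
S_f=D\Psi^T\,(S_{w^s}\circ\Psi)\,D\Psi-\langle Dw^s\circ\Psi,D^2\Psi\rangle.
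\]
On $\Psi(U)$ we know that $S_{w^s}\in\cS_6$ and $\abs{Dw^s}\leq CR$. By \eqref{eq_Psi}, it follows that $S_f\in\cS_7$ on $U$ if $\La_2$ is large. Moreover, \eqref{eq_transverse} and Proposition \ref{prop_sub}(2) show that $q=\abs{Df(x)}$ satisfies $\frac12\eta_1r\leq q\leq3R_1$. In particular, $B(x,q/C_0)\subseteq U$ by \eqref{eq_lip}. Lemma \ref{lem_level} now gives the $\al'$-Andrews condition at $x$, both inequalities for the principal curvatures, and
\[
H(x)\leq\frac{4NC_0}{\eta_1r}=\tfrac12\Htr.\qedhere
\]
\end{proof}

\subsection{Proof of the existence theorem}

\begin{proof}[Proof of Theorem \ref{thm_existence}]
Fix $\eps$ as in Convention \ref{conv}. We have then chosen, in this order, the constants $\La_0$, $\de$, $\vartheta$, $\La_1$, $\eta_1$ and $\La_2$, and all of them depend only on $\al,\be,\eps$. By \eqref{eq_trig}, there is therefore a constant $\Theta=\Theta(\al,\be,\eps)\geq2$ such that the assumption $\Htr\geq\Theta\max\{\Hth,1\}$ makes $r$ as small as was required above, and also implies
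\begin{equation}\label{eq_thick}
\rho\leq\al'/\Hth.
\end{equation}

We construct the flow inductively. Suppose that $K^+_{t_{i-1}}$ is $\al'$-Andrews, satisfies $\la_1+\ldots+\la_k\geq\be'H$ and $H\leq\frac12\Htr$, lies between $G_{t_{i-1}}$ and $L_{t_{i-1}}$, and is diffeomorphic to $G_{t_{i-1}}$. This holds for $K^+_{t_0}:=K_0$. If $K^+_{t_{i-1}}$ is empty, we stop. Otherwise we evolve it by smooth mean curvature flow until the first time $t_i$ at which $H$ reaches $\Htr$. Such a time exists, since a compact flow becomes singular in finite time and $\abs{A}\leq CH$.

By (F1), the Andrews condition and the uniform $k$-convexity persist, $t_i>t_*$, and
\begin{equation}\label{eq_gap}
t_i-t_{i-1}\geq\frac{(\al')^2}{N\Htr^2}.
\end{equation}
Hence the final domain $K^-_{t_i}$ is tame on $\R^N$. By \eqref{eq_comparison} and the monotonicity of the level set flow under inclusion,
\begin{equation}\label{eq_trap}
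G_t\subseteq K_t\subseteq L_t\qquad\text{for }t\in[t_{i-1},t_i].
\end{equation}
So Proposition \ref{prop_surgery} applies, and produces a domain $K^+_{t_i}$ that satisfies the induction hypothesis. Since $L_t$ is empty for large $t$, \eqref{eq_gap} shows that the process stops after finitely many steps.

Items (1) and (2) of Definition \ref{def_flow} hold by construction. A point of $\D K^-_{t_i}$ with $H\leq\Hth$ lies in a closed ball of radius $\al'/\Hth$ contained in $K^-_{t_i}$. Hence item (3) follows from Proposition \ref{prop_surgery}(2), \eqref{eq_thick} and $\al'\leq1$. Finally, $K^-_{t_i}$ is diffeomorphic to $K^+_{t_{i-1}}$ and thus to $G_{t_{i-1}}$, while $K^+_{t_i}$ is diffeomorphic to $G_{t_i}$. So item (4) follows from Theorem \ref{thm_barrier}(3).
\end{proof}

\subsection{Further estimates}

\begin{proof}[Proof of Theorem \ref{thm_estimates}]
We consider the flow constructed above. Assertion (2) follows from \eqref{eq_trap}, Theorem \ref{thm_barrier}(2) and \eqref{eq_trig}. For (1), we show that
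\begin{equation}\label{eq_pinch}
\la_1\geq-\frac{8\eps}{c_1}H
\end{equation}
at all points where $H$ exceeds a constant depending only on $\al,\be,\eps$. This suffices, since $c_1$, $\al'$ and $\be'$ do not depend on $\eps$. As $H<2$ for $t\leq t_*$, we may assume $t\geq t_*$.

No surgery changes the flow in $\{\ell\geq2R\}$. By \eqref{eq_lip} and \eqref{eq_tame}, every time slice $K_t$ with $t\geq t_*$ is therefore tame on $\{\ell\geq3R\}$. So Proposition \ref{prop_close} applies to $K_t$ at every scale $R'\in[6R,\ell_0]$. Taking $R'=\ell_0/2$, we get $H\leq C$ at all points with $\ell\geq\ell_0/2$.

Next, let $x\in\D K_t$ with $6R\leq\ell(x)\leq\ell_0/2$, and take $R'=\ell(x)$. The nearest point $y\in\D G_t$ lies in $\Om$, and $\abs{Dw^s(y)}\leq4R'$. By Lemma \ref{lem_level}, the domain $G_t$ satisfies $H\geq c_1/(4R')$ and $\la_1\geq-\frac{7\eps}{c_1}H$ at $y$. At a boundary point, minus the Hessian of the signed distance function has trace $H$ and smallest eigenvalue $\min\{\la_1,0\}$. The error in \eqref{eq_curvclose} is at most $C\La_2^{-p/2}/R'$. Hence \eqref{eq_pinch} holds at $x$, provided $\La_2$ was chosen large enough.

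It remains to consider the compact part of the flow where $\ell\leq6R$. It is empty for $t\leq t_*$. We have just seen that \eqref{eq_pinch} holds where $\ell=6R$. Since $6R<R_1$, it also holds on this whole part immediately after each surgery, by Proposition \ref{prop_surgery}(4). The minimum principle for $\la_1/H$, applied on each interval $[t_{i-1},t_i]$, shows that it holds throughout.
\end{proof}

\appendix

\section{Quantitative Morse functions}\label{app_morse}

For a smooth function $f$, let $\omega_f(x)$ be the larger of the two numbers $\abs{Df(x)}$ and $\min_i\abs{e_i(D^2f(x))}$. The following lemma combines a Sard-type volume estimate, as in \cite{Yo}, with the patching scheme of \cite{Do}.

\begin{lemma}\label{lem_morse}
For all $\eps\in(0,1)$ and $\Gamma<\infty$ there is $\eta=\eta(\eps,\Gamma)>0$ with the following property. Let $Z\subset\R^N$ be compact, and let $f$ be smooth on the $4$-neighborhood of $Z$, with $\abs{D^2f},\abs{D^3f}\leq\Gamma$. Then there is a smooth function $\psi$, supported in the $3$-neighborhood of $Z$, such that $\abs{D^j\psi}\leq\eps$ for $0\leq j\leq3$ and $\omega_{f+\psi}\geq\eta$ on $Z$.
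\end{lemma}

\begin{proof}
In this proof, $C$ depends only on $N$ and $\Gamma$. We begin with a local statement. Let $z\in Z$ and $\de>0$, and suppose that $\abs{D^2f},\abs{D^3f}\leq\Gamma+1$ on $B(z,2)$. We claim that there are $\eta=\eta(\de,\Gamma)\in(0,1)$ and a vector $\xi$ with $\abs{\xi}<\de$, such that $\omega_{f+\langle\xi,\cdot\rangle}\geq\eta$ on $\bar B(z,1)$.

Let $Y\subseteq\bar B(z,1)$ be the set of points where $D^2f$ has an eigenvalue of modulus less than $\eta$. It can be covered by at most $C\eta^{-N/2}$ balls of radius $\sqrt\eta$ with centers in $Y$. On each of these balls, $Df$ differs from its affine approximation at the center by at most $C\eta$. So the $\eta$-neighborhood of the image of the ball under $Df$ lies in a box with $N-1$ sides of length $C\sqrt\eta$ and one side of length $C\eta$. Hence the $\eta$-neighborhood of $Df(Y)$ has volume at most
\[
C\eta^{-N/2}\,\eta^{(N-1)/2}\,\eta=C\sqrt\eta.
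\]
For $\eta$ small it cannot contain $B(0,\de)$. Any $\xi\in B(0,\de)$ such that $-\xi$ lies outside this neighborhood has the claimed property.

Now choose a maximal $1$-separated subset of $Z$, and split it into $J=J(N)$ classes, each of which is $5$-separated. Fix a cutoff function $\zeta$ that is supported in $B(0,2)$ and equals $1$ near $\bar B(0,1)$. We modify $f$ in $J$ steps. In step $i$ we add the function
\[
x\mapsto\sum_z\zeta(x-z)\langle\xi_z,x-z\rangle,
\]
where $z$ runs over the $i$-th class, and $\xi_z$ is given by the local statement, applied to the current function with $\de=\de_i$. The summands have disjoint supports. So the sum has $C^3$-norm at most $C\de_i$, and afterwards $\omega\geq\eta_i:=\eta(\de_i,\Gamma)$ on the closed unit balls around the points of the $i$-th class. We choose the numbers $\de_i$ successively so that
\[
C\de_i\leq\frac1{2J}\min\{\eps,\eta_1,\ldots,\eta_{i-1}\}.
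\]
Then the total modification has $C^3$-norm at most $\eps$, and the steps after the $i$-th one decrease $\omega$ by at most $\eta_i/2$. Since the closed unit balls cover $Z$, the lemma holds with $\eta=\frac12\min_i\eta_i$.
\end{proof}

\end{document}
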